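\documentclass[11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand\E{\mathbb E}
\newcommand\Z{\mathbb Z}
\newcommand\F{\mathcal F}
\newcommand\G{\mathcal G}
\newcommand\en{\mathcal E}
\newcommand\Hel{\mathcal H}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\Err{\mathrm{Err}}
\newcommand\Rem{\mathrm{Rem}}
\renewcommand\labelenumi{(\roman{enumi})}
\title{Cutoff for Mildly Clumpy Riffle-Shuffles\\ via Deletion and Reinsertion of Cards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a clumpy riffle-shuffle, each card falls from the same hand as the previous
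card with probability $q>\frac12$. We prove that, for every fixed $q$
sufficiently close to $\frac12$, this shuffle of $n$ cards has a total variation
cutoff at time $\bigl(1+\frac1{2\log_2(1/q)}\bigr)\log_2n$. The best previous
upper bound was $O(\log^4n)$, and cutoff was open. In particular, the
Bayer--Diaconis constant $\frac32$ changes at first order under clumping. These
shuffles lie outside the descent algebra, and the proof replaces Hopf-algebraic
formulae by a multiscale analysis of deleting and reinserting cards.
\end{abstract}

\section{Introduction}

\subsection*{Background: shuffles with a uniform interleaving}

A riffle-shuffle consists of a cut and an interleaving. In the
Gilbert--Shannon--Reeds (GSR) model the cut is binomial and the interleaving is
uniform, and \citet{BD} proved cutoff at $\frac32\log_2n$ shuffles. In the
language of \citet{DPR}, the two steps are the coproduct and the product of the
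shuffle algebra. The convolutions of projections of \citet{Pang} allow an
arbitrary cut, recovering the shuffles of \citet{DFP}. Cutoff is now known for
biased cuts \citep{Lalley,Sellke} and for general pile sizes \citep{SSW}.

All of these results keep the interleaving uniform. The standard model without
this assumption is the Markovian one \citep{AD,Diaconis}. Let
$\omega_1,\dots,\omega_n$ be a stationary Markov chain on $\{0,1\}$ which repeats
its last value with probability $q$. Cut off as many cards as $\omega$ has zeros,
and interleave the two piles according to $\omega$. The case $q=\frac12$ is GSR,
and for $q>\frac12$ this is the \emph{clumpy shuffle}.

\citet{JM} proved that $O(\log^4n)$ such shuffles suffice, and \citet{Jiang} gives
bounds with explicit dependence on $q$. For the related Thorp shuffle of $2^d$
cards the order of the mixing time is known \citep{OpenAI}. \citet{SSW} describe
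non-uniform interleavings as the main remaining challenge, single out the clumpy
shuffle, and note that cutoff is not known for any version of it.

\subsection*{A new result: cutoff with a dependent interleaving}

Write $d_n(t)$ for the total variation distance to uniformity after $t$ clumpy
shuffles of $n$ distinct cards.

\begin{thm}\label{thm:main}
There is $q_0>\frac12$ with the following property. Fix $q\in(\frac12,q_0)$ and put
$\alpha=\log_2(1/q)$. Then, for $c>0$,
\[
\lim_{n\to\infty}d_n(\lfloor c\log_2n\rfloor)=
\begin{cases}1&\text{if }c<1+\frac1{2\alpha},\\[2pt]
0&\text{if }c>1+\frac1{2\alpha}.\end{cases}
\]
\end{thm}

With $\theta=2q-1$, the constant is $\frac32+\frac{\theta}{2\ln2}+O(\theta^2)$.
The theorem does not cover the whole Markovian family: $q_0$ is not computed, and
neither strong clumping nor $q<\frac12$ is treated.

The constant has a simple explanation. The distance between two initially
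adjacent cards grows as a Galton--Watson process of mean $2$, in which one child
has probability $q$. If $m=2^t/n$ is large, the two cards are never cut apart with
probability about $m^{-\alpha}$. These pairs bias a sum of $n$ terms by
$nm^{-\alpha}$, which is visible while it exceeds $\sqrt n$. The difficulty is to
show that no other statistic does better.

\subsection*{Deletion and reinsertion in place of the descent algebra}

The words $0101$ and $1100$ give decks with the same rising sequences but
different probabilities, so the descent algebra is not available. What survives
is that deleting a card from a riffle-shuffle leaves a riffle-shuffle. We compare
the probabilities of two decks differing by a transposition by deleting the two
cards and summing over all ways to reinsert them. Each card has about $m$
possible histories, so the relative difference has size about $m^{-1/2}$. This is
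too large by a square root. However, the difference oscillates with the positions
of the two cards, and one extra shuffle averages over these positions, provided
that the final deck does not reveal them. That proviso is a mixing statement for a
shorter stretch of the deck, and leads to an induction.

The encoding of shuffles by binary expansions follows \citet{BD}, \citet{Lalley}
and \citet{Sellke}. The reinsertion formula is an instance of the identity of
\citet{NZ} for Gibbs processes, and its weights resemble the cascades of
\citet{KP}. The exponent $\alpha$ is the classical Schr\"oder exponent of a
branching process \citep{Dubuc}.

Section~\ref{sec:points} sets up the encoding, and Section~\ref{sec:lower} proves
the lower bound. Sections~\ref{sec:one} and~\ref{sec:two} estimate the weights for
reinserting one and two cards. Section~\ref{sec:den} compares the laws for
different deck sizes, and Section~\ref{sec:upper} runs the induction.

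\section{Decks as Sets of Points}\label{sec:points}

Throughout, $\theta=2q-1$ is fixed, positive and smaller than a suitable absolute
constant. Since $\frac1{2\alpha}\ge\frac{1+\theta}2$ and $d_n$ is non-increasing,
it suffices to take $t=\lfloor(1+\beta)\log_2n\rfloor$ with
$\frac12+\frac\theta4\le\beta\le0.51$. Put
\[
d=\lfloor\log_2n\rfloor,\quad \ell_r=2^r/n,\quad m=\ell_t\asymp n^\beta,\quad
\La=\lceil\log^{100}n\rceil,\quad e(x)=e^{2\pi ix}.
\]
Congruences are modulo $1$ unless stated otherwise, and $\|x\|$ is the distance
from $x$ to $\Z$. The deck has $N=n-O(1)$ cards.

A quantity is \emph{negligible} if it is $O(n^{-C})$ for every $C$. As in
\citet{EKY}, $X\prec Y$ means that, for every $\varepsilon>0$, we have
$|X|\le n^\varepsilon Y$ outside an event of negligible probability, uniformly in
the parameters. The random variables whose moments we take are bounded by powers
of $n$, so negligible events and errors are dropped without comment. We write
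\[
\nu_1=n^{O(\theta)},\qquad \nu_2=n^{O(\theta^2)}
\]
for factors which may change from line to line. The constants in these exponents
are absolute; multiplicative constants may depend on $\theta$. The distinction
matters, because $n/m^2\lesssim n^{-\theta/2}$ absorbs $\nu_2$ but not $\nu_1$.

Two properties of the Markov labels are used repeatedly. A function which changes
by at most $c_i$ when label $i$ changes is within $\log n\,(\sum c_i^2)^{1/2}$ of
its mean, outside a negligible event \citep{Paulin}. Blocks of labels at least
$\log^2n$ apart are independent, up to a negligible total variation error.

We use inverse shuffles, which have the same $d_n$. Give the cards independent
uniform coordinates in $[0,1)$, and order them by coordinate. At \emph{level}
$r=0,\dots,t-1$, label the cards in order by a fresh Markov chain, and add $2^r$ to
each coordinate labelled $1$. This is an inverse shuffle. Let $\F_r$ be the
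information before level $r$, and $Y\subset[0,2^t)$ the final set of coordinates.
The \emph{value} of a card is the fractional part of its coordinate. Let $U$ list
the values in the final order. For $N=n$, the distance from the law of $U$ to
Lebesgue measure on $[0,1)^n$ is $d_n(t)$.

\begin{defn}
An \emph{$r$-gap} is a component of the complement of $(Y\cup\{0\})+2^r\Z$ in
$\mathbb R$. The $r$-gaps refine the $(r+1)$-gaps. The $t$-gaps in $[0,2^t)$ are
simply \emph{gaps}, numbered $0,\dots,N$. Two points \emph{collide} at level $r$ if
their $r$-gaps are congruent modulo $2^r$.
\end{defn}

\begin{lem}\label{lem:reg}
Outside a negligible event, every interval $J$ of length $g\ell_r\le2^r$ contains
$g+O((1+\sqrt g)\log^2n)$ points of $Y+2^r\Z$. The sum of $e(y)$ over these points
is $\prec1+\sqrt g+1/\ell_r$.
\end{lem}

\begin{proof}
Passing from level $s$ to $s+1$ halves both the count and the sum in conditional
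expectation. Full periods of length $2^{s+1}$ contribute no randomness, so the
deviation is $O(\log n)$ times the square root of the count. At level $0$ the
coordinates are independent and the sum has mean $O(n)$. Add the errors
geometrically, and take a union bound over a polynomial net of intervals.
\end{proof}

In particular, every $r$-gap is shorter than $\La\ell_r$, and every $(r+1)$-gap
contains $\prec1$ of the $r$-gaps.

For labels $a,b$ put $\langle a,b\rangle=1+\theta$ if $a=b$, and $1-\theta$
otherwise. The final coordinates have joint density $2^{-tN}\mathcal W(Y)$, where
$\mathcal W$ is the product of $\langle a,b\rangle$ over all levels and all
adjacent cards. Hence
\[
\la(y):=\frac{\mathcal W(Y\cup y)}{\mathcal W(Y)}=\prod_{r<t}\la_r(y),\qquad
\la_r(y)=\frac{\langle a,b\rangle\langle b,c\rangle}{\langle a,c\rangle}.
\]
Here $b$ is the digit of $2^r$ in $y$, and $a,c$ are the labels of the neighbours
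of $y$ at level $r$; factors involving a missing neighbour are omitted. The
function $\la_r$ is constant on $r$-gaps and has period $2^{r+1}$. Moreover
\begin{equation}\label{eq:moments}
\la_r=e^{O(\theta)},\qquad \E[\la_r(y)\mid\F_r]=1,\qquad
\E[\la_r(y)^2\mid\F_r]\le\sigma=1+O(\theta^2),
\end{equation}
where $\sigma$ is the second moment when both neighbours exist. Set $\la_r=1$ for
$r\ge t$, and $\la_{a,b}=\prod_{a\le r<b}\la_r$. A superscript $x$ means that a
weight is computed in $Y\cup x$. The weight for inserting two points is
$\la(y,x)=\la(x)\la^x(y)$. Its factor at level $r$ is $\la_r(y)\la_r(x)$ if the
points do not collide, and $2q\la_r(y)$ if they lie in the same $r$-gap.

For a function $G$ of $Y$, let $f_G$ be the density of the signed measure
$\E[G(Y);U\in\cdot\,]$, and let $f=f_1$. A superscript $-$ refers to a deck with
cards removed. If $U$ arises from $U^-$ by inserting the value $v$ after entry $k$,
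then
\begin{equation}\label{eq:insert}
f_G(U)=\frac Nn f^-_{G'}(U^-),\qquad
G'(Y)=\frac1m\sum_{x\equiv v,\ x\in\text{gap }k}\la(x)\,G(Y\cup x).
\end{equation}
We suppress the constant factor $N/n$. Note also that, given the other cards, a
card's coordinate has density at most $\nu_12^{-t}$.

\section{A Branching Process and the Lower Bound}\label{sec:lower}

The distance between successive zeros of the label chain has generating function
\[
\psi(z)=qz+\frac{(1-q)^2z^2}{1-qz}=z\,\frac{q-\theta z}{1-qz}.
\]
Let $\psi_j(z)=\sum_g\pi_j(g)z^g$ be its $j$th iterate. So $\pi_j$ is the law of
generation $j$ of a Galton--Watson process of mean $2$. Divided by $2^j$, this
generation has mean $1$, a uniformly bounded exponential moment and, for $j\ge1$,
variance bounded below. In particular its mass beyond $\La2^j$ is negligible.

\begin{lem}\label{lem:gw}
Let $0<|\xi|\le\frac12$.
\begin{enumerate}
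\item There is $k=k(\xi)$ with $2^k\asymp1/|\xi|$ such that
$|\psi_k(e(\xi))|\le1-c$, and $|1-\psi_j(e(\xi))|\ge c2^j|\xi|$ for $j<k$.
\item $|\psi_j(e(\xi))|\asymp(2^j|\xi|)^{-\alpha}$ when $2^j|\xi|\ge1$.
\item The differences of $\pi_j$ satisfy
$|\nabla^i\pi_j(g)|\lesssim2^{-j\alpha}g^{\alpha-1-i}$ for $i=0,1,2$.
\end{enumerate}
\end{lem}

\begin{proof}
Take the largest $k\ge1$ for which $2^k|\xi|$ is below a small constant, or $k=1$
if there is none. Taylor expansion (or aperiodicity, in the second case) gives
(i), and also $|\psi_k(e(\xi))|\ge c$. The function $\psi(z)/z=q+O(|z|)$ has no
zero in the closed unit disc. Hence $|\psi_j(z)|\asymp q^j|z|$ on every smaller
disc, giving (ii).

By the exponential moment, $|\psi_k(e(\zeta))|\le1-c/2$ for complex $\zeta$ with
$|\zeta-\xi|\le c'|\xi|$. Cauchy's estimate bounds the $p$th derivative of
$\psi_j(e(\xi))$ by $C_p|\xi|^{-p}(2^j|\xi|)^{-\alpha}$; for $j<k$ this follows
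from the moments. In the Fourier inversion formula for $\nabla^i\pi_j(g)$, a
smooth dyadic piece $|\xi|\asymp x$ therefore contributes
$O(x^{1+i}(2^jx)^{-\alpha}\min(1,(xg)^{-4}))$. Summing over $x$ gives (iii), since
$\alpha<1$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Assume $\alpha\beta<\frac12$. Let $(y_a)$ enumerate $Y+2^r\Z$ in increasing order,
and set
\[
S_r=\sum_{a=1}^n\sum_{g\ge1}\pi_{t-r}(g)\,e(y_{a+g}-y_a).
\]
Then $S_t=\sum_{a\in\Z/n}e(U_{a+1}-U_a)$, which has mean square $n$ under Lebesgue
measure. So it suffices to show that $|S_t|\gtrsim nm^{-\alpha}$ with high
probability.

Let $t-r\le0.99d$. If $\omega$ is the word of labels at level $r$ and $\bar\omega$
its complement, the points retained for level $r+1$ are the zeros of the cyclic word
$\omega\bar\omega$. Changing one letter changes $S_{r+1}$ by
$O(1+\sum_gg|\nabla\pi_{t-r-1}(g)|)\prec1$. If the word were a stationary Markov
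chain across its two seams, then $\E[S_{r+1}\mid\F_r]$ would equal $S_r$. Each
non-negligible term sees at most one seam, and near a seam the word can be coupled
with a stationary chain by changing $\prec1$ letters. Thus
$S_{r+1}-S_r\prec\sqrt n$.

It remains to evaluate $S_r$ for $j=t-r=\lfloor0.99d\rfloor$. Write
$\ell=\ell_r\lesssim n^{-0.48}$, so that $2^j\ell=m$. Split the sum over $g$
smoothly into a part $g\lesssim G_0=n^{0.01}/\ell$ and dyadic parts
$g\asymp G\ge G_0$. The first part has $\pi_j$-mass $O(n^{0.01}m^{-\alpha})$, and
there Lemma~\ref{lem:reg} gives $y_{a+g}-y_a=g\ell+O(n^{-0.2})$.

For a dyadic part, cut the range of $a$ into blocks of length $G$, and sum by parts
in both $a$ and $a+g$. Lemmas~\ref{lem:reg} and~\ref{lem:gw}(iii) give a
contribution
\[
\prec\frac nG\,2^{-j\alpha}G^{\alpha-1}(G+\ell^{-2})
\le nm^{-\alpha}\bigl(\ell+(G\ell)^{\alpha-2}\bigr).
\]
The same bound holds with $g\ell$ in place of $y_{a+g}-y_a$. Therefore
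$S_r=n\psi_j(e(\ell))+o(nm^{-\alpha})$, and Lemma~\ref{lem:gw}(ii) finishes the
proof.
\end{proof}

\section{Reinserting One Card}\label{sec:one}

This section shows that the total weight for inserting a value $u$ in an interval
$J$ is a function of $u$ times a function of $J$, up to a square-root error. The
first lemma handles the upper levels.

Let $d\le b\le r\le t$, and let $\mu$ be an $\F_b$-measurable signed measure. In
(i) and (ii) below, $\mu$ consists of a density and of atoms at least $1$ apart,
all polynomially bounded. Define
\[
Q(J)=\sup\sum_i\mu(J_i)^2,\qquad
\mu_r^*(J)=\sup_{J'\subset J}\Bigl|\int_{J'}\la_{b,r}\,d\mu\Bigr|,
\]
where the suprema run over partitions of $J$ into intervals, and over subintervals.

\begin{lem}\label{lem:upper}
Let $|J|\le2^b$ and $S\ge1$.
\begin{enumerate}
\item $\E[\mu_r^*(J)^2\mid\F_b]\prec\nu_2Q(J)+n^{-10}$.
\item If $Q(J')\prec S^2(|J'|+\tau)$ for all $J'\subset J$, then $\mu_r^*(J)^2$ and
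$\sum_{r\text{-gaps }K}\mu_r^*(K\cap J)^2$ are both
$\prec S^2(\nu_2(|J|+\ell_r)+\nu_1\tau)$.
\item If $\mu\ge0$ and $\mu(J')\prec|J'|+\tau$ for all $J'\subset J$, then
$\int_J\la_{b,r}\,d\mu\prec|J|+\ell_r+e^{O(\theta(r-b))}\tau$. The same holds with
each $\la_s$ replaced by $\la_s^2/\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Splitting $J$, assume that it contains no multiple of $2^b$. The points in $J$ are
then thinned, level after level, by independent Markov chains. Run this thinning
for $k=r-b$ levels on a two-sided sequence of points, and let $a_j$ be the
resulting weight of the $j$th initial gap. The sequence $(a_j)$ is stationary with
mean $1$. The weights $\la_{b,r}$ on the $b$-gaps of $J$ have this law, except
that a missing neighbour amounts to averaging over its label. By Jensen's
inequality this only lowers second moments.

Put $C_k(z)=\sum_{g\ge0}\E[a_0a_g]z^{g+1}$. For $g\ge1$, weighting the first level
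by its two factors amounts to inserting two retained points into the chain, with
total factor $4$. For $g=0$ we have $\E a_0^2=\sigma^k$. Hence
\[
C_0(z)=\frac z{1-z},\qquad C_{k+1}(z)=2C_k(\psi(z))+(\sigma-2q)\sigma^kz.
\]
Iterate this $\min(k,k(\xi))$ times and apply Lemma~\ref{lem:gw}(i), using
$|C_j(z)|\le\sigma^j/(1-|z|)$ inside the disc. The result is
$|C_k(e(\xi))|\lesssim\sigma^k/|\xi|$. So the spectral measure of $(a_j)$ has total
mass at most $\nu_2$, and density $O(\nu_2/|\xi|)$ away from $0$.

Let $\mu_j$ be the mass of the $j$th $b$-gap in $J$, and
$\hat\mu(\xi)=\sum\mu_je(j\xi)$. Parseval's identity for sums over $L$ consecutive
indices gives $\int_{|\xi|\le1/(2L)}|\hat\mu|^2\lesssim Q(J)/L$. Summation by parts
gives $|\hat\mu|^2\lesssim Q(J)$ for $|\xi|\le1/n$. Summing over dyadic $L$ shows
that $\E(\sum a_j\mu_j)^2\lesssim\nu_2Q(J)\log n$. To pass to the supremum, write
$J'$ as a union of $O(\log n)$ dyadic intervals, up to an error $n^{-10}$ in the
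integral, and use that $Q$ is superadditive. This proves (i).

For (ii), cut $J$ into \emph{$r$-windows} of length $\La\ell_r$, and let $B_r$ be a
deterministic $\prec$-bound for $\mu_r^*$ on each of them. By Lemma~\ref{lem:reg},
windows ten apart use distant labels at every level, so they may be treated as
independent given $\F_b$. A sum of independent variables in $[0,B]$ is $\prec$ its
mean plus $B$. Each $r$-window meets $\prec1$ of the $r$-gaps, and on these
$\la_{r,r'}$ is constant. So (i) shows that we may take
\[
B_{r'}=e^{O(\theta(r'-r))}\bigl(2^{r'-r}\nu_2S\sqrt{\ell_r+\tau}+B_r\bigr),
\qquad B_b=S\sqrt{\ell_b+\tau}.
\]
Use this $O(1/\varepsilon)$ times, with $r'-r\le\varepsilon d$. As
$e^{O(\theta)}<\sqrt2$ and $\varepsilon$ is arbitrary, we may take
$B_r=S(\nu_2\sqrt{\ell_r}+\nu_1\sqrt\tau)$. The same independence now bounds the sum
of $(\mu_r^*)^2$ over the windows, hence over the $r$-gaps, by
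$\nu_2Q(J)+B_r^2$. This is the second assertion of (ii). It controls the squared
differences for the increment from $r$ to $r+1$ of the martingale
$\int_{J'}\la_{b,r}\,d\mu$, and the first assertion follows.

For (iii), run the same argument for sums over windows, with
$\E[\int\la_{b,r}\,d\mu\mid\F_b]\le\int d\mu$ in place of (i).
\end{proof}

For $0\le a\le d$ define
\begin{gather*}
X^a_r(u,J)=\sum_{y\in J\cap(u+2^a\Z)}\la_{a,r}(y),\qquad
Z^a(u)=2^{-d}X^a_{a+d}(u,[0,2^{a+d})),\\
A^a_r(J)=2^{-a}\int_J\la_{a+d,r}(y)\,dy,\qquad E^a_r=X^a_r-Z^aA^a_r\qquad(r\ge a+d).
\end{gather*}
We omit $a$ when $a=0$, and omit $r$ when all levels are included. Also put
$Z_r(u)=2^{-r}X_r(u,[0,2^r))$ for $r\le d$.

\begin{prop}\label{prop:one}
\begin{enumerate}
\item We have $Z^a\prec1$ and $Z_r-Z\prec e^{O(\theta r)}2^{-r/2}$. Also
$A^a(J)\prec2^{-a}(|J|+m)$ and $A_r(J)\prec|J|+\ell_r$.
\item If $|J|\le\nu_2n$, then
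$\E[\sup_{J'\subset J}E^a_r(u,J')^2\mid\F_a]\prec\nu_2(2^{-a}|J|+1)$, and
$E_r(u,J)\prec\nu_2\sqrt{|J|+\ell_r}+\nu_1$.
\item There is $\tilde Z(u)\prec1$ such that
$X(u,J)-\tilde Z(u)A(J)\prec\nu_2\sqrt{|J|+m}$ for all $|J|\le n^{1.1}$.
\item We have $\sum_{y\in J,\,y\equiv u}\la(y)^2\prec\nu_2(|J|+m)$. If
$|J|\ge m/4$, then $m\prec X(u,J)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $a=0$. The general case is the same after rescaling by $2^a$, since only
Lemma~\ref{lem:reg} is used about $\F_a$.

For $r<d$ an $r$-gap contains $\prec1$ points of $u+\Z$. So the martingale $Z_r$
has increments $\prec e^{O(\theta r)}2^{-r/2}$. Together with
Lemma~\ref{lem:upper}(iii), this gives (i). Likewise, the increments of the
supermartingale $\sigma^{-r}\sum_{y\in J,\,y\equiv u}\la_{0,r}(y)^2$ deviate from
their means by $\prec e^{O(\theta r)}(\sqrt{|J|+1}+2^{-r/2}|J|)$. Hence
\begin{equation}\label{eq:squares}
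\sum_{y\in J,\,y\equiv u}\la_{0,r}(y)^2\prec\nu_2\bigl(|J|+e^{O(\theta r)}\bigr)
\qquad(r\le d).
\end{equation}

Let $\mu=\sum_{y\equiv u}\la_{0,d}(y)\delta_y-Z(u)\,dy$, so that
$E_r(u,J)=\int_J\la_{d,r}\,d\mu$. Then $\mu(J)$ is the final value of the
martingale $X_r(u,J)-Z_r(u)|J|$. Its increment is
\[
\sum_{y\equiv u,\ y\bmod2^{r+1}}\la_{0,r}(y)(\la_r(y)-1)
\bigl(n_J(y)-2^{-r-1}|J|\bigr),
\]
where $n_J(y)$ counts the representatives of $y$ in $J$. The last factor has
absolute value at most $1$, so its square is at most $n_J(y)+2^{-r-1}|J|$.
Concentration bounds $\mu(J)^2$ by a quantity additive in $J$, and therefore
\[
Q(J)\prec\sum_{r\le d}\ \sum_{y\in J,\,y\equiv u}\la_{0,r}(y)^2+\nu_2|J|.
\]
The right side has mean $\prec\nu_2(|J|+1)$, and it is $\prec\nu_2|J|+\nu_1$ by
\eqref{eq:squares}. Lemma~\ref{lem:upper} gives (ii), after splitting $J$ into at
most $\nu_2$ pieces.

For (iii), the measure $(\la_r-1)\la_{d,r}\,d\mu$ has period $2^{r+1}$. By
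Lemma~\ref{lem:upper}(ii) and concentration, an interval $J'$ no longer than a
period has mass $\prec\nu_2\sqrt{|J'|+m}$. Separating the full periods at each
level gives
\[
E(u,J)-\zeta(u)|J|\prec\nu_2\sqrt{|J|+m},\qquad\text{for some }
\zeta(u)\prec\nu_2n^{-1/2}.
\]
Similarly, (i) and concentration give
\begin{equation}\label{eq:A}
A_r(J)-|J|\prec\sqrt{|J|\ell_r}+\ell_r\qquad(|J|\le2^d).
\end{equation}
So $A(J)-|J|\prec(|J|+n)\sqrt{m/n}$ for every $J$, and $\tilde Z=Z+\zeta$ works.

The first part of (iv) follows from \eqref{eq:squares} and
Lemma~\ref{lem:upper}(iii). For the second, take $|J|=m/4$. Omitting the first
$\varepsilon d$ levels from $Z$, or the last $\varepsilon d$ levels from $A$, changes
it by a factor of at most $n^{\varepsilon}$. After these omissions $Z=1+o(1)$ and
$A(J)=(1+o(1))|J|$, by the estimates above. Now apply (ii).
\end{proof}

\section{Reinserting Two Cards}\label{sec:two}

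\begin{defn}
A \emph{profile of width $w$ at $z$} is a function $\varphi$ on gap numbers,
supported within $w\log^2n$ of $z$, with total variation $O(1/w)$. Put
$X_\varphi(u)=m^{-1}\sum_k\varphi(k)X(u,\text{gap }k)$. Two profiles of width $w$ with
disjoint supports, at \emph{centres} $z$ and $z'$, define the \emph{minor}
\[
M=X_\varphi(u)X_{\varphi'}(u')-X_\varphi(u')X_{\varphi'}(u).
\]
The values $u,u'$ are \emph{separated} if $\|u-u'\|\ge n^{-1/2}$. The centres are
\emph{non-resonant} if $z-z'$ is at distance at least $n^{0.6}$ from every non-zero
multiple of $n2^{-\lceil d/100\rceil}$.
\end{defn}

By summation by parts, $X_\varphi(u)$ is a combination of terms $X(u,J)$ with
$|J|\prec wm$, whose coefficients have total size $O(1/(wm))$. So $X_\varphi\prec1$.
By Proposition~\ref{prop:one}(iii), we may fix $\eta=C_0\theta^2$, with $C_0$
absolute, so that outside a negligible event
\begin{equation}\label{eq:minor}
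|M|\le s_w:=n^\eta(wm)^{-1/2}\qquad\text{for }1\le w\le w_*:=n^{1+3\eta}/m.
\end{equation}
All widths below lie in this range. Note that
\begin{equation}\label{eq:contract}
s_{w_*}^2=n^{-1-\eta},\qquad w^2s_w^2\le n^{1+5\eta}/m^2\le n^{-\theta/3}.
\end{equation}

We need to know how a minor depends on a third card. Let $x$ lie in gap $k$ of $Y$,
and let $\varphi,\varphi'$ be profiles for $Y\cup x$. At most one of them, say
$\varphi$, will be non-zero on the two parts of gap $k$; call its values there
$\varphi_-$ and $\varphi_+$. Write
\begin{equation}\label{eq:split}
M(Y\cup x)=M^{\rm out}(Y)+M^{\rm in}+\Err.
\end{equation}
Here $M^{\rm out}$ is the minor of $Y$ with the same profiles on all gaps other than
$k$, and with $0$ on gap $k$. The second term is
\[
M^{\rm in}=T(u)X_{\varphi'}(u')-T(u')X_{\varphi'}(u),\qquad
T(u)=\frac1m\sum_{y\equiv u,\ y\in\text{gap }k}\la^x(y)
(\varphi_-1_{y<x}+\varphi_+1_{y>x}),
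\]
with $X_{\varphi'}$ computed in $Y$. Define the \emph{influence}
\[
I_w(z,z',k)=\iint_{\text{separated}}\E\Bigl[\frac1m\int_{\text{gap }k}
\sup_{\varphi,\varphi'}\Err^2\,dx\Bigr]du\,du'.
\]
In this definition $\Err$ is counted as $0$ when $(\varphi_-,\varphi_+)\ne(0,0)$ and
$\min(\|u-x\|,\|u'-x\|)<n^{-0.6}$. For $z\ne z'$ define also
\[
\chi(z,z')=\iint_{\text{separated}}\E\Bigl(\frac1{m^2}\sum_{y,y'}
|\la(y,y')-\la(y)\la(y')|\Bigr)^2du\,du',
\]
where $y\equiv u$ runs over gap $z$ and $y'\equiv u'$ over gap $z'$.

\begin{prop}\label{prop:infl}
For $R\ge w^2$,
\[
\sum_z\frac1R\sum_{z'}\Bigl(\chi(z,z')+\sum_kI_w(z,z',k)\Bigr)
\prec\nu_2n^{-\theta/2}.
\]
Here $z'$ runs over the non-resonant indices with $0<|z-z'|\le R$, and $k$ over the
indices within $\La^2w^2$ of $z$ or $z'$.
\end{prop}

\begin{proof}
Put $H=\La wm\le\nu_2n$, and fix $x$. The gaps in the support of a profile lie in an
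interval $I=[jH,(j+2)H]$, and each such $I$ serves $\prec w$ centres. So sums over
centres may be replaced by averages over the intervals $I$ within a given distance
(at least $H$) of $x$. In this proof, \emph{mean square} refers to this average,
together with the averages over the values and over $Y$.

\emph{Counting collisions.} If $y\equiv u$ lies outside the gap of $x$ and collides
with $x$ at level $r$, then
\begin{equation}\label{eq:near}
y\text{ is within }\La\ell_r\text{ of }x+2^r(\Z\setminus\{0\}).
\end{equation}
Let $r_+$ be the largest $r\in[d,t)$ for which some point of $I$ satisfies
\eqref{eq:near}, if there is one. Each value of $r_+$ occurs for a fraction
$\prec H/2^{r_+}$ of the intervals. The points which satisfy \eqref{eq:near} for some
$r\ge d$ lie in $\prec\nu_2$ intervals of length $\prec\ell_{r_+}$.

Let $r_-$ be the least $r\ge0$ with $\|u-x\|\le\La\ell_r$. Each value of $r_-$ occurs
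for a set of $u$ of measure $\prec2^{r_-}/n$. A collision at a level $r<d$ requires
$r\ge r_-$, and it confines $y$ to $\prec1$ deterministic classes modulo $2^r$. So
there are $\prec H/2^r$ such points $y\in I$ if $2^r\le H$. If $2^r>H$ there are
$\prec1$, and there are none for all but a fraction $\prec H/2^r$ of the intervals.

Let $H\rho$ be the number of $y\equiv u$ in $I$ satisfying \eqref{eq:near} for some
$r<t$. These counts show that the mean square of $\rho$ is
\begin{equation}\label{eq:rho}
\prec\nu_2\cdot\begin{cases}
n^{-1}&\text{in general},\\
n^{-1.4}+m/(nH)&\text{on the set }\|u-x\|\ge n^{-0.6},\\
n^{-1.01}&\text{on that set, if only }r\le t-d/100\text{ is counted}.
\end{cases}
\end{equation}
By Lemma~\ref{lem:reg}, non-resonance excludes collisions above level $t-d/100$
between points near the two centres. Hence the terms $\chi$ contribute
$\prec\nu_1n^{-0.01}$ in total.

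One part of $\Err$ is $T$ multiplied by the change in $X_{\varphi'}$. It is
$\prec\nu_1\rho/w$, and it occurs for $\prec w$ indices $k$. So it also contributes
$\prec\nu_1n^{-0.01}$.

The other part of $\Err$ is the change in $M^{\rm out}$ when $\la$ is replaced by
$\la^x$. We claim that the change in
\begin{equation}\label{eq:det}
X(u,J)X(u',J')-X(u,J')X(u',J),
\end{equation}
maximised over $J\subset I$ and $J'\subset I'$ disjoint from the gap of $x$, has mean
square $\prec\nu_2H^3/n$. Since $m^{-1}\int dx=n$, this part then contributes
$\prec n\cdot w^2\cdot\nu_2/(nH)\le\nu_2w_*/m$, as required.

The terms quadratic in the change of $X$ are bounded by $\nu_1H^4\rho\rho'$, where
$\rho$ and $\rho'$ involve different values and different intervals. At least one of
$u,u'$ is $n^{-0.6}$ away from $x$, so the first two lines of \eqref{eq:rho} suffice
for these terms. By symmetry it remains to vary $X(u,\cdot)$ alone. Write
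$\la^x/\la=\kappa_+\kappa_-$, where $\kappa_+$ collects the levels $r\ge d$, and use
\[
\kappa_+\kappa_--1=(\kappa_+-1)+(\kappa_--1)+(\kappa_+-1)(\kappa_--1).
\]

\emph{Upper levels.} Telescoping shows that the first term changes $X(u,J)$ by
\[
\sum_{d\le r\le r_+}\sum_Kc_KX_r(u,K\cap J),\qquad
c_K=(\la_r^x-\la_r)\la^x_{r+1,t}\text{ on }K.
\]
Here $K$ runs over the $\prec\nu_2$ relevant $r$-gaps of $Y\cup x$ which have an
endpoint $x_K$ in $x+2^r\Z$. We have
$|c_K|\lesssim e^{O(\theta(r_+-r))}\la_{r+1,t}(x_K)$, so
$\E[c_K^2\mid\F_r]\lesssim\nu_2e^{O(\theta(r_+-r))}$. Substitute $X_r=ZA_r+E_r$ and use
Proposition~\ref{prop:one}. The terms $E_r$ change \eqref{eq:det} by
$\prec\nu_2H\sqrt{\ell_{r_+}}$ in $L^2$. The terms $A_r$ appear multiplied by
expressions such as
\[
Z(u)X(u',J')-Z(u')X(u,J')\prec\nu_2\sqrt H,
\]
once the variations of $X(u,\cdot)$ and $X(u',\cdot)$ are combined; this is possible
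because $c_K$ does not depend on the value. They contribute
$\prec\nu_2\ell_{r_+}\sqrt H$, which is smaller. The mean square is thus
$\prec\nu_2\sum_{r_+}H^2\ell_{r_+}\cdot H/2^{r_+}\prec\nu_2H^3/n$.

\emph{Lower levels.} Telescoping in the other direction shows that the second term
changes $X(u,J)$ by
\[
\sum_{r_-\le r<d}\sum_yc_yX^{r+1}(y,J),\qquad
c_y=\la^x_{0,r}(y)(\la^x_r-\la_r)(y).
\]
Here $y$ runs over $\prec1$ deterministic classes modulo $2^{r+1}$. Put $a=r+1$. Then
$c_y$ is $\F_a$-measurable, and $\E c_y^2\lesssim\nu_2e^{O(\theta(r-r_-))}$. In
\eqref{eq:det} it multiplies
\begin{equation}\label{eq:col}
X^a(y,J)X(u',J')-X^a(y,J')X(u',J).
\end{equation}
Suppose $2^r\le H$. Expand $X(u',\cdot)=\sum_{y'}\la_{0,a}(y')X^a(y',\cdot)$ over the
classes $y'\equiv u'$ modulo $2^a$; the coefficients have sum $\prec2^a$. Substitute
$X^a=Z^aA^a+E^a$. The terms $A^a(J)A^a(J')$ cancel, and
Proposition~\ref{prop:one}(i),(ii) bound the mean square of \eqref{eq:col}, given
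$\F_a$, by $\prec\nu_2H^3/2^r$. If $2^r>H$, the same bound follows from the count of
collisions, from \eqref{eq:moments} and from $X(u',\cdot)\prec H$. The sum over $r$ is
geometric, so the mean square is
$\prec\nu_2\sum_{r_-}(H^3/2^{r_-})(2^{r_-}/n)\prec\nu_2H^3/n$.

\emph{Both.} The third term involves $\prec\nu_2(1+\ell_{r_+}2^{-r_-})$ deterministic
points $y$, each contributing at most $e^{O(\theta(r_+-r_-))}\la(y)$. For given
$r_\pm$, its contribution to the mean square is therefore
\[
\prec\nu_2\frac{H^3}n\,e^{O(\theta(r_+-r_-))}
\bigl(2^{r_--r_+}+2^{r_+-r_-}n^{-2}\bigr)\lesssim\nu_2\frac{H^3}n.\qedhere
\]
\end{proof}

The term $M^{\rm in}$ involves two cards in the same gap. It determines the cutoff
time, so its remainder must be estimated without even a factor $\nu_2$.

\begin{prop}\label{prop:same}
Let $D(u,v)=m^{-2}\sum\la(y,x)$, summed over $y\equiv u$ and $x\equiv v$ in gap $k$
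with $y<x$. On the set where $\|u\|,\|v\|,\|u-v\|\ge n^{-0.6}$,
\[
D(u,v)=BZ(u)Z(v)+B_1(u)Z(v)+Z(u)B_2(v)+\Rem(u,v).
\]
Here $B\prec1$ does not depend on $u,v$, both $B_1,B_2\prec\nu_2m^{-1/2}$, and
$\iint\E\,\Rem^2\prec m^{-2\alpha}$.
\end{prop}

\begin{proof}
Put $r_1=\lfloor1.01d\rfloor$, $\Delta=\ell_{r_1}\asymp n^{0.01}$ and
$r_2=\lfloor d/10\rfloor$.

\emph{Pairs in different $r_1$-gaps.} Such a pair lies in two different $r$-gaps
$K<K'$ inside one $(r+1)$-gap, for a unique $r\ge r_1$. Ignoring other collisions,
these pairs contribute
\[
\frac1{m^2}\sum_{r\ge r_1}(2q)^{t-r-1}\sum_{K<K'}
\la_{r,t}(K)\la_r(K')X_r(u,K)X_r(v,K').
\]
The ignored collisions are of the form \eqref{eq:near} with $2^r\prec m$. They cause
an error $\prec\nu_1/(n\|u-v\|)$, whose square has integral $\prec\nu_1n^{-1.4}$.

Lemma~\ref{lem:upper}(iii), with mass $\ell_r$ on each $r$-gap, gives
$\sum_K\la_{r,t}(K)\prec m/\ell_r$. Substitute $X_r=ZA_r+E_r$, where $A_r\prec\ell_r$
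and $E_r\prec\nu_2\sqrt{\ell_r}$. The terms with no factor $E_r$ contribute
$\prec\sum_rq^{t-r}$ to $B$. Those with one factor contribute
$\prec\nu_2m^{-1/2}\sum_r(\sqrt2q)^{t-r}$ to $B_1$ or $B_2$. Those with two are
\[
\prec\nu_2(2q)^{t-r_1}/m=\nu_2\Delta^{\alpha-1}m^{-\alpha}\le m^{-\alpha},
\]
since $1-\alpha\ge\theta$.

\emph{Pairs in the same $r_1$-gap.} Let $\gamma$ be the measure which gives each
$y\equiv u$ the mass $\sum_x\la_{0,r_1}(y,x)$, summed over the $x>y$ with $x\equiv v$
in the $r_1$-gap of $y$. These pairs contribute
\begin{equation}\label{eq:nearpairs}
\Bigl(\frac\Delta m\Bigr)^\alpha\frac1{m\Delta}
\int_{\text{gap }k}\la_{r_1,t}\,d\gamma.
\end{equation}
Fix $J$ with $|J|\le\La m$. In $\gamma(J)$ we may assume $x-y\le\La\Delta$. Discard
the pairs separated by a multiple of $2^{r_2}$, at a cost
$\prec\nu_1\Delta^2m2^{-r_2}$. For $r_2\le r\le r_1$, the contribution of a remaining
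pair has conditional expectation
\[
\la_{0,r}(y,x)\,2^{r_1-r}\pi_{r_1-r}(g+1)
\]
given $\F_r$, where $g$ counts the points of $Y+2^r\Z$ between $y$ and $x$. This is
the recursion from the proof of Lemma~\ref{lem:upper}, now with the factor $2q$ at
$g=0$.

Group the increments of this martingale according to the cell containing
$y\bmod2^r$, using dyadic cells of length about $\La\Delta$. Cells ten apart use
distant labels. There are $\prec\min(m,2^r)/\Delta$ groups, each
$\prec\nu_1\Delta^2(1+m/2^r)$. By Hoeffding's inequality each increment is
$\prec\nu_1\Delta mn^{-0.045}$.

At level $r_2$ we have $g\ge n^{0.29}$, and $g$ equals $(x-y)/\ell_{r_2}$ up to a
relative error $n^{-0.1}$. Interpolate $\pi_{r_1-r_2}$ linearly, and define the
probability density $p(\delta)=\pi_{r_1-r_2}(\delta/\ell_{r_2})/\ell_{r_2}$. By
Lemma~\ref{lem:gw},
\begin{equation}\label{eq:p}
p(\delta)+\delta|p'(\delta)|\lesssim\Delta^{-\alpha}\delta^{\alpha-1}.
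\end{equation}
There are no collisions below level $r_2$. Hence, by periodicity, the measure
$\mu=\gamma-\Delta\bar D\,dy$ satisfies $\mu(J)\prec\nu_1\Delta mn^{-0.045}$, where
\[
\bar D=2^{-r_2}\sum_{y\equiv u,\ 0\le y<2^{r_2}}\ \sum_{x\equiv v,\ x>y}
\la_{0,r_2}(y)\la_{0,r_2}(x)\,p(x-y).
\]
Also $|\mu|(J)\prec\nu_1\Delta(|J|+1)$, so
$Q(J)\prec\nu_1\Delta^2mn^{-0.045}(|J|+1)$. Lemma~\ref{lem:upper}(ii) gives
$\int_{\text{gap }k}\la_{r_1,t}\,d\mu\prec\nu_1\Delta mn^{-0.022}\le m$. So
\eqref{eq:nearpairs} equals $(\Delta/m)^\alpha B'\bar D$ up to an error
$\prec m^{-\alpha}$, where $B'=m^{-1}\int_{\text{gap }k}\la_{r_1,t}\,dy\prec1$. Since
$Z-Z_{r_2}\prec1/\Delta$, it remains to show that
\begin{equation}\label{eq:Dbar}
\E\bigl(\bar D-Z_{r_2}(u)Z_{r_2}(v)\bigr)^2\lesssim
\Delta^{-2\alpha}\|u-v\|^{2\alpha-2},
\end{equation}
whose right side is integrable.

Below level $r_2$, the distinct classes of points of $u+\Z$ and $v+\Z$ are at least
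$n^{0.29}$ cards from each other and from the ends of the deck. So the two sequences
$\la_{0,r_2}(u+j)$ and $\la_{0,r_2}(v+j)$ may be taken to be independent, and
stationary on $\Z/2^{r_2}$. The second moments of each depend only on the $2$-adic
valuation $i$ of the difference of the indices, and are $O(\sigma^i)$. Their
normalised Fourier coefficients are therefore orthogonal, with mean square
$O((\sigma/2)^r)$ at a frequency of exact denominator $2^r$.

In the Fourier basis $\bar D$ is diagonal, with multiplier
$\hat p(\xi)=\sum_{\delta\equiv v-u}p(\delta)e(\xi\delta)$. By \eqref{eq:p} and
summation by parts,
\[
|\hat p(0)-1|\lesssim\Delta^{-\alpha}\|u-v\|^{\alpha-1},\qquad
|\hat p(\xi)|\lesssim\Delta^{-\alpha}
\bigl(\|\xi\|^{-\alpha}+\|u-v\|^{\alpha-1}\bigr).
\]
So the left side of \eqref{eq:Dbar} is
$\lesssim\Delta^{-2\alpha}\sum_r(\sigma/2)^{2r}(4^{\alpha r}+2^r\|u-v\|^{2\alpha-2})$.
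This converges because $\sigma<1+\theta=2^{1-\alpha}$.
\end{proof}

\section{Riffles on an Interval and Decks of Different Sizes}\label{sec:den}

\begin{defn}
Let $V$ be an interval of at least $\La$ positions. A \emph{riffle on $V$} is a
random labelling of $V$ which is independent on at most ten subintervals, the
\emph{pieces}. On each piece it is the Markov chain conditioned on its number of
zeros, and possibly on the labels just outside the piece. In a piece of length $g$
the number of zeros must be $g/2+O(\sqrt g\log n)$.

List the entries in $V$ labelled $0$, followed by those labelled $1$. The places in
this list are \emph{slots}, and $z_i$ is the random position which feeds slot $i$.
For a function $F$ of $U$, let $\mathsf R_VF$ be the function of the new list
obtained by averaging $F$ over the riffle. Let $\mathsf S_VF$ be the average of $F$
over all permutations of the entries in $V$.
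\end{defn}

Suppose that slots $i-L$ and $i+L$ have the same label and belong to the same piece,
with $L\ge\La$. The \emph{stretch of radius $L$} is the set of positions between
$z_{i-L}$ and $z_{i+L}$. Outside a negligible event, the following hold.
\begin{itemize}
\item We have $z_i-\E z_i=O(\sqrt{|V|}\log n)$, and the stretch has length at most
$5L$.
\item Conditioning on the labels outside the stretch, on its endpoints and on up to
three further $z_j$ gives a riffle on the stretch. This remains true if the position
$z_i$ is conditioned on and deleted.
\item Given only the endpoints and the labels outside, the law of $z_i$ is a profile
of width $\sqrt L$, up to negligible tails.
\end{itemize}
The first two follow from concentration. The constant in the definition of a riffle
increases, but this will happen only boundedly often. For the third,
$z_i-z_{i-L}$ is a sum of $L$ independent variables with law $\pi_1$, conditioned on
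the sum of $2L$ of them. Tilt $\pi_1$ exponentially so that the conditioning is at
the mean. The local limit theorem then bounds the total variation by $O(L^{-1/2})$.

We shall twice restrict attention to convenient transpositions. Outside a
negligible event, no arc of length $2n^{-1/2}$ contains a tenth of the values in $V$.
This follows from Lemma~\ref{lem:reg} and the density bound $\nu_12^{-t}$. Suppose
that some pairs of indices are declared \emph{admissible}, in such a way that any two
indices are both admissible with at least half of all indices. We use the identities
\begin{equation}\label{eq:paths}
(ij)=(ik)(jk)(ik),\qquad (ij)=(ik)(ij)(jk).
\end{equation}
The first reduces any transposition to admissible ones. In the second, every factor
moves the value that starts at $k$. So every transposition is a product of at most
nine admissible transpositions of separated values. Choosing each $k$ uniformly among
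the valid indices gives paths of bounded congestion.

\begin{prop}\label{prop:den}
There are numbers $\delta(k)$ with $\sum_k\delta(k)\prec1$ such that, for every
$\varepsilon>0$ and all large $n$,
\[
\int\bigl(n^{-\varepsilon}f^-(U^-)-f(U)\bigr)_+\,dU\le\delta(k),
\]
where $U^-$ is $U$ with entry $k$ deleted.
\end{prop}

\begin{proof}
Inequalities between densities in this proof hold up to errors of $L^1$ norm
$O(n^{-3})$.

\emph{A crude bound.} By the density bound, the probability that some $2000$
consecutive gaps have total length below $mn^{-0.01}$ is
$O(n(\nu_1n^{-0.01})^{1998})\le n^{-9}$. Given a gap, resample the cards inside a
block of $2000$ gaps containing it, keeping their values and order. The conditional
law is within a factor $\nu_1$ of uniform. So, with conditional probability
$\gtrsim1/\nu_1$, the given gap takes up half of the block. By \eqref{eq:insert},
\begin{equation}\label{eq:crude}
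f(U)\ge n^{-0.02}f^-(U^-).
\end{equation}

\emph{Local flatness.} Let $G_j$ be the indicator that gap $j$ has length at least
$m/4$, and let $G$ be $1$ or $G_j$. Let $\tau$ exchange two non-adjacent entries at
distance at most $10\La$, with separated values. Apply \eqref{eq:insert} to both
cards. The function $G$ at most restricts one of them to an interval, and a fraction
$\prec n^{-1/2}$ of the pairs of insertions collide. So Proposition~\ref{prop:one}(ii)
and two uses of \eqref{eq:crude} give
\[
|f_G-f_G\circ\tau|\le n^{-0.2}f^-\le n^{-0.1}f.
\]
By \eqref{eq:paths}, it follows that $|f_G-f_G\circ\tau|\le n^{-0.09}f$ for every fixed
permutation $\tau$ of $10\La$ consecutive entries. The same argument applies to the
densities $f^\circ_G$ after $t-1$ levels, with the same threshold $m/4$.

\emph{The last shuffle.} The sequence $U$ is a riffle of the sequence $U^\circ$ after
$t-1$ levels. Gap $k$ at time $t$ contains a translate of gap $z_k$ at time $t-1$.
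Suppose that slot $k$ is not within $\La$ of an end of its pile, and resample the
labels in its stretch of radius $\La$. By local flatness, the resulting permutation of
$U^\circ$ may be ignored, at a cost $O(n^{-0.09})f^\circ$. What remains is the average
of $G_{z_k}$ over the law of $z_k$.

By Lemma~\ref{lem:reg}, any $\log^{10}n$ consecutive gaps at time $t-1$ include one of
length at least $m/4$. The law of $z_k$ has total variation $O(\log^{-50}n)$. So this
average is at least $\log^{-11}n$. Therefore $f_{G_k}\ge f/\log^{12}n$, up to an $L^1$
error of $O(n^{-3})$ plus the probability that slot $k$ is within $\La$ of an end of
its pile. These errors sum to $O(\La)$. Apply this to the smaller deck, and conclude
by \eqref{eq:insert} and Proposition~\ref{prop:one}(iv).
\end{proof}

\section{The Upper Bound}\label{sec:upper}

Assume that $\alpha\beta>\frac12$, and let $K=\lceil6/\theta\rceil$. At most $2K$ cards
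will be deleted, so indices shift by bounded amounts. We replace $\delta$, $\chi$ and
$I_w$ by their maxima over such shifts and over the deck sizes involved. This changes
their sums by bounded factors.

\begin{defn}
A \emph{test of depth $j$} is a function $G$ of a configuration of $n-2j$ cards which
is a product of at most $j$ factors. Each factor $c$ is $M/s_w$ truncated to $[-1,1]$,
for some minor $M$ with non-resonant centres $z,z'$. Write
$I_G(k)=\sum_cI_w(z,z',k)/s_w^2$, summed over the factors. Each factor has its own
separated values $u,u'$, and all integrals below include integration over these.

The test \emph{suits} $V$ if the supports of its profiles avoid the gaps adjacent to
the positions in $V$, with at most one \emph{exceptional} profile, whose width
satisfies $w^2\le|V|$.
\end{defn}

The first lemma collects the results of Section~\ref{sec:two}. A position
\emph{touches} a profile if an adjacent gap lies in its support.

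\begin{lem}\label{lem:swap}
Let $\tau$ exchange the non-adjacent positions $k$ and $l$, where $l$ touches no
profile of $G$. Let $f^-$ refer to the other entries, and integrate only over separated
values $v,v'$ in these two positions. Put
$\epsilon=\chi(k,l)+\nu_2(I_G(k)+I_G(l))$.
\begin{enumerate}
\item If $k$ touches no profile, then $f_G-f_G\circ\tau=f^-_{G^-M_{kl}}+F$ with
$\int F^2/f^-\prec\epsilon$. Here $G^-$ is $G$ with its profiles renumbered for the
smaller deck, and $M_{kl}$ is the minor of the two vacated gaps, at the values $v,v'$.
\item If $k$ touches exactly one profile, of width $w$, then
\[
\int(f_G-f_G\circ\tau)^2/f^-\prec\epsilon+\nu_2/m+m^{-2\alpha}(ws_w)^{-2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:insert}, $f_G-f_G\circ\tau=f^-_\Gamma$, where $\Gamma$ is
$m^{-2}\sum_{x\equiv v,\,x'\equiv v'}\la(x,x')G(Y\cup\{x,x'\})$ minus the same with
$v,v'$ exchanged. For any $\Gamma$ we have
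$\int(f^-_\Gamma)^2/f^-\le\iint\E\Gamma^2\,dv\,dv'$.

First remove $x'$ from the argument of $G$. This changes the sum by at most
$m^{-1}\sum_x\la(x)\Gamma_x$, where
$\Gamma_x=m^{-1}\sum_{x'}\la^x(x')\sum_c|\Err|/s_w$. By Cauchy--Schwarz and
Proposition~\ref{prop:one}(iv), the square of this change is
\[
\prec\frac1m\sum_x\la(x)\Gamma_x^2\prec
\frac1m\sum_x\la(x)\,\frac{\nu_2}m\sum_{x'}\sum_c\frac{\Err^2}{s_w^2}.
\]
By \eqref{eq:insert} for $x$, this has integral $\prec\nu_2I_G(l)$. Next replace
$\la(x,x')$ by $\la(x)\la(x')$, at a cost $\chi(k,l)$. Finally apply \eqref{eq:split}
for $x$ to each factor and drop $\Err$, at a cost $\nu_2I_G(k)$. This proves (i).

In (ii), let $u,u'$ be the values of the touched factor. Discard the set where one of
$u,u',v,v'$, or a difference between one of $u,u'$ and one of $v,v'$, is within
$n^{-0.6}$ of an integer. As $\Gamma\prec1$ after the second replacement, this costs
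$\prec n^{-0.6}\le1/m$. By \eqref{eq:minor} the truncation of the touched factor may be
ignored. The term $M^{\rm out}/s_w\prec1$ multiplies $M_{kl}$, and contributes
$\prec s_1^2$.

For $M^{\rm in}$, note that
$m^{-1}\sum_x\la(x)T(u)=\varphi_-D(u,v)+\varphi_+D(v,u)$, where $\varphi_\pm=O(1/w)$.
Also $Z(u)X_{\varphi'}(u')-Z(u')X_{\varphi'}(u)\prec\nu_2s_w$.
Proposition~\ref{prop:same} therefore gives
\[
\frac1{ms_w}\sum_{x\equiv v}\la(x)M^{\rm in}=PZ(v)+P_1+\frac{P_2}{ws_w}.
\]
Here $P\prec\nu_2$ does not depend on $v$, while $P_1\prec\nu_2m^{-1/2}$ and $P_2$ has
mean square $\prec m^{-2\alpha}$. Multiply by the sum over $x'$, and antisymmetrise in
$v,v'$. The first term becomes $\prec\nu_2m^{-1/2}$ by Proposition~\ref{prop:one}(ii),
and (ii) follows.
\end{proof}

Let $h(a,b)=(a-b)^2/(a+b)$. It is jointly convex, as is $a^2/b$, and it is comparable
to $(\sqrt a-\sqrt b)^2$. For a riffle on $V$ and a test $G$ which suits $V$, put
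\[
\Hel(G,V)=\int h(\mathsf R_Vf_{2+G},\mathsf S_Vf_{2+G}).
\]
Let $W=\sqrt{|V|}\log^2n$ and $\bar z_i=\E z_i$. Call a pair of slots admissible if:
\begin{itemize}
\item $|\bar z_i-\bar z_j|\ge|V|/100$;
\item $\bar z_i,\bar z_j$ are non-resonant, with margin $2n^{0.6}$;
\item at least one of $\bar z_i,\bar z_j$ is more than $2W$ from the support of the
exceptional profile.
\end{itemize}
Any two slots are both admissible with most slots. Define
\[
\en(G,V)=\frac1{|V|}\sum_{\text{admissible }i,j}\ \int_{\text{separated}}
\frac{(\mathsf R_Vf_G-\mathsf R_Vf_G\circ\tau_{ij})^2}{\mathsf R_Vf^-},
\]
where $f^-$ is evaluated on the entries other than those in slots $i,j$.

The walk by a uniformly random transposition of $|V|$ symbols has spectral gap
$2/(|V|-1)$ \citep{DS}. Apply the corresponding Poincar\'e inequality to
$\sqrt{\mathsf R_Vf_{2+G}}$ on each orbit, and use \eqref{eq:paths}. This bounds
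$\Hel(G,V)$ by a constant times a sum like $\en$, with numerators coming from $2+G$
and with denominators $\mathsf R_Vf+\mathsf R_Vf\circ\tau_{ij}$.

Where $\mathsf R_Vf\ge\frac12n^{-\varepsilon}\mathsf R_Vf^-$, we may change the
denominator. By two uses of Proposition~\ref{prop:den}, the remaining set has
$\mathsf R_Vf^-$-measure at most $2n^\varepsilon\E[\delta(z_i)+\delta(z_j)]$. There use
$h(a,b)\le|a-b|$ and Cauchy--Schwarz. With $\delta(V)=\sum_{k\in V}\delta(k)$, the
result is
\begin{equation}\label{eq:poincare}
\Hel(G,V)\prec\en'+\sqrt{\en'\,\delta(V)},\qquad\en'=\en(G,V)+\en(1,V).
\end{equation}

Let $L_0=0$ and $L_p=2^{p-1}\La$ for $p\ge1$. Put $w_0=1$ and $w_p=\sqrt{L_p}$. Define
\[
\Phi(z)=\frac{\nu_2}{m^2}+m^{-2\alpha}+s_{w_*}^2+n^{-\theta/3}\delta(z)
+\nu_2\sum_{w,R}\frac1R\sum_{z'}\Bigl(\chi(z,z')+\sum_kI_w(z,z',k)\Bigr).
\]
Here $w$ runs over the $w_p\le w_*$, and $R$ over the powers of two in $[w^2,2n]$. The
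inner sums are those of Proposition~\ref{prop:infl}. By that proposition,
\eqref{eq:contract} and $\alpha\beta>\frac12$, there is $c>0$ with
\begin{equation}\label{eq:Phi}
\sum_z\Phi(z)\le n^{-c}.
\end{equation}

\begin{prop}\label{prop:induct}
Let $G$ be a test of depth $j\le K$ which suits $V$, and put
\[
\mathcal B_j=\frac{\nu_2\sqrt{|V|}}m+\frac{m^{-2\alpha}}{ws_w^2}
+\sum_{k\in V}\Bigl(\Phi(k)+\nu_2I_G(k)+n^{-(K-j)\theta/3}\Bigr).
\]
The second term is present only if there is an exceptional profile, of width $w$. Then
$\Hel(G,V)\prec\mathcal B_j+\delta(V)$, and if $j<K$ then
$\en(G,V)\prec\mathcal B_j$. The exponents in the factors $\nu_2$ do not depend on $j$.
\end{prop}

\begin{proof}
For $j=K$ the claim is trivial, as $\Hel=O(1)$. We proceed by downward induction. By
\eqref{eq:poincare}, it suffices to bound $\en(G,V)$.

Let $g_i$ be the distance from $\bar z_i$ to the ends of the pieces and to the
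exceptional support. For an admissible pair of slots $i,i'$, put
$g=\min(g_i,g_{i'},|V|/100)$.

\emph{Pairs with $g<100(W+\La)$.} There are $\prec|V|^{3/2}$ of these, and at most
$\prec w|V|$ of them touch the exceptional profile. By convexity we may condition on
all the labels and apply Lemma~\ref{lem:swap}. For fixed labels, summing over slots is
the same as summing over positions. So these pairs contribute $\prec\mathcal B_j$.

\emph{The other pairs.} Lemma~\ref{lem:swap}(i) applies, and its error terms again
contribute $\prec\mathcal B_j$. The main term is the average of $f^-_{G^-M_0}$ over the
labels, where $M_0=M_{z_iz_{i'}}$.

Let $P$ be the largest index with $L_P\le\min(g/100,w_*^2)$. The stretches of radius
$L_P$ around $i$ and $i'$ are disjoint, and they avoid all the profiles of $G$. So
$G^-$ does not depend on the labels inside them. For $1\le p\le P$, let $\G_p$ be
generated by the endpoints of the two stretches of radius $L_p$ and by the labels
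outside them. These $\sigma$-fields decrease. With the configuration held fixed, put
$M_p=\E[M_0\mid\G_p]$. This is a minor of width $w_p$ with centres $z_i,z_{i'}$, and
\[
M_0=M_P+\sum_{p<P}(M_p-M_{p+1}).
\]
There are $O(\log n)$ terms, so we may treat them separately. By \eqref{eq:minor}, the
term $M_P$ contributes $\lesssim n^{2\eta}/(m\sqrt g)+s_{w_*}^2$. Summing over the pairs
and dividing by $|V|$ gives $\prec\nu_2\sqrt{|V|}/m+|V|s_{w_*}^2$.

Fix $p<P$ and condition on $\G_{p+1}$. Let $V_1,V_2$ be the stretches of radius
$L_{p+1}$, viewed in the deck without the two cards, and let
$\mathsf S=\mathsf S_{V_1}\mathsf S_{V_2}$. A symmetrised function takes the same value
for all orders of the entries within the stretches. By linearity, it follows that
\begin{equation}\label{eq:cancel}
\E\bigl[\mathsf Sf^-_{G^-(M_p-M_{p+1})}\bigm|\G_{p+1}\bigr]=0.
\end{equation}
Condition further on $z_i$, $z_{i'}$, $z_{i\pm L_p}$ and $z_{i'\pm L_p}$. This fixes the
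profiles of $M_p$ and $M_{p+1}$, and leaves independent riffles on $V_1$ and $V_2$. Write
$\mathsf R=\mathsf R_{V_1}\mathsf R_{V_2}$. By \eqref{eq:cancel}, we must bound
$\int F^2/F_0$, where
\[
F=\E\bigl[(\mathsf R-\mathsf S)f^-_{G^-(M_p-M_{p+1})}\bigm|\G_{p+1}\bigr],
\qquad F_0=\E[\mathsf Rf^-\mid\G_{p+1}].
\]

Let $c_p$ be the truncation of $M_p/s_{w_p}$, and let $G'$ run over $1$, $G^-c_p$ and
$G^-c_{p+1}$. These are tests of depth $j+1$ which suit $V_1$ and $V_2$. The function
$G^-(M_p-M_{p+1})$ is a combination of the three functions $2+G'$, with coefficients
$O(s_{w_p})$. Where $F_0\ge\frac12\mathsf Sf^-$, Cauchy--Schwarz gives
\[
F^2/F_0\lesssim s_{w_p}^2\sum_{G'}
\E\bigl[h(\mathsf Rf^-_{2+G'},\mathsf Sf^-_{2+G'})\bigm|\G_{p+1}\bigr].
\]
Elsewhere the same bound holds, because $|F|\lesssim s_{w_p}F_0$ by \eqref{eq:cancel},
and $F_0\lesssim h(F_0,\mathsf Sf^-)$. Replace $\mathsf R$ by $\mathsf S$ one stretch at
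a time, using convexity and the triangle inequality for the Hellinger distance. The term
$p$ then contributes at most a constant times
\begin{equation}\label{eq:recursion}
s_{w_p}^2\sum_{G'}\E\bigl[\Hel(G',V_1)+\Hel(G',V_2)\bigr].
\end{equation}

Insert the induction hypothesis into \eqref{eq:recursion}, sum over the pairs and divide
by $|V|$. Since $|V_1|,|V_2|\prec w_p^2$, the terms are as follows.
\begin{itemize}
\item The first two terms of $\mathcal B_{j+1}$ give
$\prec|V|(\nu_2/m^2+m^{-2\alpha})$, which is part of $\sum_{k\in V}\Phi(k)$.
\item In the influence of the new factor $c_p$ or $c_{p+1}$, the normalisation cancels
against $s_{w_p}^2$. What is left is bounded by the last term of $\Phi$, with
$R\asymp|V|$.
\item The remaining terms are sums over $k\in V_1\cup V_2$ of $\Phi(k)$, $\delta(k)$,
$\nu_2I_G(k)$ and $n^{-(K-j-1)\theta/3}$. Each $k\in V$ lies in these stretches for
$\prec w_p^2|V|$ pairs. So it receives a total coefficient
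$\prec w_p^2s_{w_p}^2\le n^{-\theta/3}$, by \eqref{eq:contract}.
\end{itemize}
All three are $\prec\mathcal B_j$. The exponents do not accumulate with the depth: fix
those displayed in $\mathcal B_j$ first, and then those in $\Phi$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Perform one more inverse shuffle, and condition on its number of zeros. Outside a
negligible event this is a riffle on $V=\{1,\dots,n\}$, and the resulting list of values
has density $\mathsf R_Vf$. The unordered values are independent and uniform, so
$\mathsf S_Vf=1$. Proposition~\ref{prop:induct} with $j=0$ and $G=1$, together with
\eqref{eq:Phi}, gives
\[
\en(1,V)\prec\nu_2\sqrt n/m+n^{-c}+n^{-1}.
\]
The right side is at most a negative power of $n$, and $\delta(V)\prec1$. By
\eqref{eq:poincare}, $\Hel(1,V)\to0$. Hence $\int|\mathsf R_Vf-1|\to0$, and so
$d_n(t+1)\to0$.
\end{proof}

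\end{document}
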